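# The size of the homotopy groups of the complements to singular hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cohomology of a perverse sheaf on a generic affine chart of projective space is computed by a complex of vanishing cycles, whose terms have dimensions $\delta_0,\delta_1,\dots$. We show that for a simple sheaf the differentials have rank at least $\delta_k\delta_{k+1}/(\delta_k+\delta_{k+1})$. This bounds the intersection Betti numbers of any projective variety in terms of Euler characteristics of linear sections. It also bounds the multiplicity of each root of the order of $\pi_n(\mathbf C^{n+1}-V)$, for a hypersurface $V$ with arbitrary isolated singularities. For rational singularities the multiplicities are $O(d^{n-1})$, where $d=\deg V$. The bound is attained by surfaces of every even degree and by threefolds of every degree $d\ge2$.

## 0. Introduction.

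Zariski discovered that the fundamental group of the complement to a plane curve depends on the position of its singular points. Libgober [L] found the counterpart in higher dimensions. Let $V\subset\mathbf P^{n+1}$, $n\ge2$, be a hypersurface of degree $d\ge 2$ with isolated singularities, and let the hyperplane at infinity be generic. Then $\pi_1(\mathbf C^{n+1}-V)=\mathbf Z$, and the next homotopy group which can be non-zero is $\pi_n$. After tensoring with $\mathbf Q$ it is a semisimple torsion module over $\mathbf Q[t,t^{-1}]$. Denote by $m_\lambda$ the multiplicity of $\lambda$ as a root of its order.

How large can special position of the singularities make $m_\lambda$? The two divisibility theorems of [L] bound it by the sum of the local multiplicities and by the multiplicity at infinity. The latter is of order $d^n$. For nodal hypersurfaces $m_\lambda$ is the superabundance of a linear system (cf. [Di], [DS]). For cuspidal plane curves, bounds linear in $d$ were studied in [CL] and [K].

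Let $\mu_p$ and $T_p$ be the Milnor number and the monodromy operator of a singular point $p$, and put
$$e_\lambda=\sum_p\bigl(\mu_p+\dim\ker(T_p-\lambda)\bigr).$$
We prove, with no restriction on the type of the singularities, that
$$m_\lambda\ \le\ \frac{(d-1)^{n-1}\,e_\lambda}{d^2(d-1)^{n-1}-e_\lambda}.\tag{0.1}$$
The local divisibility theorem gives $m_\lambda\le\sum\mu_p$, while (0.1) gives $m_\lambda\le 4d^{-2}\sum\mu_p$ as long as $e_\lambda\le\frac12d^2(d-1)^{n-1}$. Equality holds in (0.1) for the Kummer quartic, the Barth sextic, the Segre cubic, the Burkhardt quartic, and two infinite series.

This is a special case of a general theorem in Lefschetz theory. A generic flag of affine subspaces attaches to a perverse sheaf on $\mathbf P^N$ a complex $\cdots\to C_1\to C_0$. Let $\delta_k=\dim C_k$. Our main result, Theorem 3.1, is that for a simple sheaf
$$\operatorname{rank}(C_{k+1}\to C_k)\ \ge\ \frac{\delta_k\,\delta_{k+1}}{\delta_k+\delta_{k+1}}.\tag{0.2}$$
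For a smooth projective variety $X$ of dimension $m$, the number $\delta_k$ is the class of a generic linear section of codimension $k$. In this case (0.2) gives, for $k\ge1$ and $\delta_k\ne0$,
$$b_{m-k}(X)-b_{m-k-2}(X)\ \le\ \frac{\delta_k\,(\delta_k^2-\delta_{k-1}\delta_{k+1})}{(\delta_{k-1}+\delta_k)(\delta_k+\delta_{k+1})}.\tag{0.3}$$
Classical Lefschetz theory bounds the left side by $\delta_k$, and the Khovanskii–Teissier inequalities say that the right side is non-negative (cf. [Z] and [H] for uses of such bounds). Inequality (0.3) sharpens both facts: primitive cohomology below the middle dimension forces a definite gap in the Khovanskii–Teissier inequality.

The proof rests on Mochizuki's Bogomolov–Gieseker inequality for filtered local systems [M]. The idea of obtaining inequalities for a plane configuration from parabolic structures on a blow-up, with optimized weights on the exceptional curves, appears in the work of Panov [P] and de Borbon–Panov [BP] on arrangements. Here the filtered object is the dual of a space of cocycles, and the filtrations come from the braid monodromy.

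The paper is arranged as follows. Section 1 defines the complex and states the two main results that we quote. In section 2 we prove an inequality for representations of the group of a plane curve and deduce (0.2) on $\mathbf P^2$. Section 3 reduces the general case to this one. In section 4 we prove (0.1) and the estimate $m_\lambda=O(d^{n-1})$ for rational singularities. Section 5 contains the cases of equality. They show that the exponent $n-1$ is optimal for $n=2,3$. We make no such claim for $n\ge4$, and the method says nothing about the $\mathbf Z$-torsion of $\pi_n$.

## 1. Preliminaries.

All sheaves have complex coefficients and are algebraically constructible. Perverse sheaves are normalized as in [BBD].

Let $P$ be a perverse sheaf on $\mathbf P^N$. Choose a generic hyperplane $H$ and a generic flag $\mathbf P^N=\Lambda_0\supset\Lambda_1\supset\cdots$, with $\Lambda_k$ of codimension $k$. Put $A_k=\Lambda_k-H$. By the affine Lefschetz theorem (cf. [Be, Lemma 3.3]),
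$$H^i(A_k,A_{k+1};P)=0\qquad\text{for } i\ne-k.$$

**Definition 1.1.** The *Lefschetz complex* of $P$ has terms $C_k=H^{-k}(A_k,A_{k+1};P)$. Its differentials $\partial_k:C_{k+1}\to C_k$ are the connecting maps of the triples. We put
$$\delta_k(P)=\dim C_k,\qquad R(P)=\dim\ker\partial_0.$$

The cohomology of this complex at $C_k$ is $H^{-k}(A_0,P)$. Moreover
$$\delta_k=(-1)^k\bigl(\chi(A_k,P)-\chi(A_{k+1},P)\bigr),\qquad R(P)=\dim H^{-1}(A_0,A_2;P).\tag{1.1}$$
The complex is unchanged if $\mathbf P^N$ is embedded linearly in a larger projective space.

**Lemma 1.2.** If $P$ is simple and its support has dimension greater than $k$, then $P|_{\Lambda_k}[-k]$ is simple.

**Proof.** The sheaf $P$ is the intersection complex of an irreducible local system on a smooth irreducible locally closed subvariety $X^\circ$. Intersection complexes commute with transversal restriction, up to shift. By the Lefschetz theorem for quasi-projective varieties [GM], $X^\circ\cap\Lambda_k$ is connected and its fundamental group surjects onto that of $X^\circ$. ∎

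We call a complex on a projective space *constant* if its cohomology sheaves are constant. Let $I$ be the incidence variety of points and hyperplanes in $\mathbf P^N$, with projections $p_1,p_2$. The Radon transform is $\operatorname{Rad}_N K=Rp_{2*}p_1^*K[N-1]$.

**Theorem 1.3** (Brylinski [Br]; cf. [KW, Ch. IV]). Modulo constant complexes, $\operatorname{Rad}_N$ is an equivalence of categories which is exact for the perverse $t$-structures. In particular ${}^pH^iK$ and ${}^pH^i\operatorname{Rad}_NK$ have the same number of non-constant simple constituents.

Now let $S$ be a smooth projective surface and $D=\bigcup D_i$ a divisor with simple normal crossings. A *filtered local system* is a local system $E$ on $S-D$ together with, for each $i$, a finite decreasing filtration $F_i$ by local subsystems on $U_i-D$. Here $U_i$ is a tubular neighbourhood of $D_i$, and the filtrations are indexed by real weights. For two filtrations of a vector space put
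$$\langle F,F'\rangle=\sum_{a,b}ab\,\dim \mathrm{Gr}_F^a\mathrm{Gr}_{F'}^b .$$
The characteristic classes are
$$c_1(E)=\sum_i\Bigl(\sum_a a\dim \mathrm{Gr}^a_{F_i}\Bigr)D_i,$$
$$2\,\mathrm{ch}_2(E)=\sum_i\langle F_i,F_i\rangle D_i^2+2\sum_{i<j}\ \sum_{z\in D_i\cap D_j}\langle F_i,F_j\rangle_z .$$
Given an ample class $L$, one calls $E$ *stable* if
$$\frac{c_1(E')\cdot L}{\operatorname{rank}E'}<\frac{c_1(E)\cdot L}{\operatorname{rank}E}$$
for all non-zero proper local subsystems $E'$, taken with the induced filtrations.

**Theorem 1.4** (Mochizuki [M, Theorem 1.6, Proposition 1.7, Corollary 6.8]). A stable filtered local system satisfies
$$2\,\mathrm{ch}_2(E)\le \frac{c_1(E)^2}{\operatorname{rank}E}.$$

In [M] the filtrations are increasing, so the weights there are the negatives of ours. No condition is imposed on the local monodromies.

## 2. An inequality obtained from a generic pencil.

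Let $B=\bigcup B_i\subset\mathbf P^2$ be a non-empty reduced curve. Choose generic affine coordinates $x,y$. Then:

- the line at infinity is transversal to $B$;
- the common point $o$ of the vertical lines is not on $B$;
- vertical tangents at smooth points of $B$ are simple;
- no branch at a singular point has a vertical tangent.

Let $G=\pi_1(\mathbf C^2-B)$. For $p\in B\cap\mathbf C^2$, let $G_p$ be the fundamental group of the complement to $B$ in a small ball about $p$.

Let $E$ be a finite dimensional representation of $G$. If a group $G'$ maps to $G$, write $I(G')$ for the sum of the spaces $(g-1)E$, $g\in G'$. It is enough to let $g$ run over generators of $G'$. Let $r_i=\dim(g-1)E$, where $g$ is a meridian of $B_i$. Denoting by $\ell_p$ the vertical line through $p$, put
$$\nu=\sum_i r_i\deg B_i,\qquad \nu_p=\sum_i r_i\,(\ell_p\cdot B_i)_p,\qquad \rho_p=\dim I(G_p).$$
One has $\nu_p=\rho_p$ unless $p$ is a singular point or a point of vertical tangency.

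**Theorem 2.1.** Assume that all $r_i>0$. Assume also that $E$ has a proper subrepresentation $K$ which contains every proper subrepresentation and satisfies $K\cap(g-1)E=0$ for all meridians $g$. Then
$$\nu+\sum_p(\nu_p-\rho_p)\ \le\ \frac{\nu^2}{\dim E}.\tag{2.1}$$

**Proof.** *Step 1: the surface.* Choose a finite covering $C\to\mathbf P^1$ of the $x$-line, of degree $s$, on which the roots $y_k(x)$ of the equation of $B$ become rational functions. Blow up $o$ and pull back the resulting ruled surface to $C$.

The roots give sections $\sigma_k$, disjoint from the section $\sigma_\infty$ which lies over $o$. They are mutually disjoint over the poles of $x$. Let $\eta$ be the pull-back of the class of a line. It is nef, and $\eta^2=s$. Both $\sigma_k$ and $\eta$ have degree $1$ on the fibres and degree $0$ on $\sigma_\infty$, so they are numerically equivalent. Write $\rho_k=r_i$ if $\sigma_k$ lies over $B_i$.

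A *cluster* is a triple $q=(c,j,J)$. Here $c\in C$ is not a pole of $x$, $j\ge1$ is an integer, and $J$ is an equivalence class with at least two elements for the relation
$$\operatorname{ord}_c(y_k-y_l)\ge j .$$
There are finitely many clusters. In order of increasing $j$, blow up the common point over $c$ of the proper transforms of the sections $\sigma_k$, $k\in J$. Each centre lies on a section, so it is a smooth point of its fibre. Call the resulting surface $S$.

Let $\mathcal E_q$ be the total transform on $S$ of the exceptional curve of $q$. The proper transforms $\tilde\sigma_k$ are disjoint, and
$$\tilde\sigma_k\equiv\eta-\sum_{q:\,k\in J_q}\mathcal E_q,\qquad \mathcal E_q^2=-1,\qquad \eta\cdot\mathcal E_q=0,\qquad \mathcal E_q\cdot\mathcal E_{q'}=0\quad(q\ne q').\tag{2.2}$$

Let $D$ be the union of $\sigma_\infty$, the $\tilde\sigma_k$, and the fibres over the poles of $x$ and over the points carrying clusters. It has simple normal crossings. The map $S-D\to\mathbf C^2-B$ is surjective on fundamental groups, because by Zariski's theorem this is already true for a general fibre. So $E$ defines a local system on $S-D$ whose local subsystems are the subrepresentations of $E$.

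*Step 2: the filtrations.* Near $\tilde\sigma_k$, let $I_k$ be the image of $g-1$, where $g$ is the loop around $\tilde\sigma_k$. Since $g$ is central in the group of the punctured neighbourhood, $I_k$ is a local subsystem. Its rank is $\rho_k$.

For a cluster $q=(c,j,J)$, take a small bidisc about its centre, on the surface on which that centre is blown up. The complement of $D$ in this bidisc fibres over a punctured disc in $C$. The fibre is a disc $\Delta_q$ punctured at the points $y_k$, $k\in J$. The group of the fibre is normal in the group of the total space. Hence $I_q=I(\pi_1\Delta_q)$ is a local subsystem near the support of $\mathcal E_q$. Put
$$\rho_q=\operatorname{rank}I_q,\qquad \nu_q=\sum_{k\in J}\rho_k .$$
Then $0<\rho_q\le\nu_q$. Where both sides are defined, we have $I_k\subset I_q$ for $k\in J_q$, and $I_{q'}\subset I_q$ for $q'$ infinitely near to $q$.

Let $\alpha$ run over the indices $k$ and the clusters $q$. Define divisors $Z_\alpha=\sum_i z_{\alpha i}D_i$ by
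$$Z_k=\tilde\sigma_k,\qquad Z_q=\frac{\nu_q}{\rho_q}\,\mathcal E_q .$$
Near any point of $D$, the subspaces $I_\alpha$ for which $Z_\alpha$ passes through that point form a chain. Define $F_i$ by giving a non-zero vector $v$ the weight
$$\sum_{\alpha:\ v\in I_\alpha}z_{\alpha i}.$$

A basis adapted to the chain shows that, along $D_i$ (for $i=j$) and at each crossing point,
$$\langle F_i,F_j\rangle=\sum_{\alpha,\beta}z_{\alpha i}z_{\beta j}\min(\rho_\alpha,\rho_\beta).$$
Together with (2.2) this gives
$$c_1(E)=\sum_\alpha\rho_\alpha Z_\alpha=\sum_k\rho_k\tilde\sigma_k+\sum_q\nu_q\mathcal E_q\equiv\nu\eta$$
and
$$\begin{aligned}2\,\mathrm{ch}_2(E)&=\sum_{\alpha,\beta}\min(\rho_\alpha,\rho_\beta)\,Z_\alpha\cdot Z_\beta\\&=\Bigl(s\nu-\sum_q\nu_q\Bigr)+2\sum_q\frac{\nu_q^2}{\rho_q}-\sum_q\frac{\nu_q^2}{\rho_q}\\&=s\nu+\sum_q\frac{\nu_q}{\rho_q}(\nu_q-\rho_q).\end{aligned}$$

*Step 3: stability.* A proper local subsystem $E'$ lies in $K$, so it meets each $I_k$ trivially. Therefore $c_1(E')$ is supported on the exceptional curves, and $c_1(E')\cdot\eta=0$. On the other hand $c_1(E)\cdot\eta=s\nu>0$.

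Only finitely many divisors can occur as $c_1(E')$. Hence $E$ is stable for every rational ample class sufficiently close to $\eta$. Theorem 1.4 yields
$$s\nu+\sum_q\frac{\nu_q}{\rho_q}(\nu_q-\rho_q)\le\frac{s\nu^2}{\dim E}.\tag{2.3}$$

*Step 4: counting clusters.* Every term of the sum in (2.3) is non-negative. Fix a point $p$ which is singular or is a point of vertical tangency. Let $c\in C$ lie over $x(p)$, with ramification index $s_c$. Let $J$ be the set of roots taking the value $y(p)$ at $c$.

Suppose that $p$ is singular. No branch has a vertical tangent, so $y_k-y(p)=O(x-x(p))$ for $k\in J$. Thus $q=(c,j,J)$ is a cluster for $1\le j\le s_c$. The disc $\Delta_q$ contains all the points near $p$ in which a nearby vertical line meets $B$. So $\pi_1\Delta_q$ surjects onto $G_p$, and $\nu_q=\nu_p$, $\rho_q=\rho_p$. These clusters contribute at least $s_c(\nu_p-\rho_p)$.

Suppose that $p$ is a point of tangency on $B_i$. Then $G_p$ is generated by one meridian, so $\rho_p=r_i$ and $\nu_p=2r_i$. The two roots differ by a function of order $s_c/2$. There are therefore $s_c/2$ clusters, each contributing $2r_i$. The total is again $s_c(\nu_p-\rho_p)$.

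Since $\sum_c s_c=s$, dividing (2.3) by $s$ gives (2.1). ∎

We apply this theorem to the following representation. Let $W$ be a non-trivial irreducible representation of $G$. Call a cocycle $u:G\to W$ *parabolic* if $u(g)\in(g-1)W$ for every meridian $g$. Let $Z$ be the space of parabolic cocycles of $G$, and define $Z_p$ for $G_p$ in the same way.

**Lemma 2.2.** The space $E=Z^*$ is a representation of $G$ with the following properties.

a) $\dim(g-1)E=\dim(g-1)W$ for every meridian $g$.

b) $\dim I(G_p)\le\dim Z_p$.

c) $E$ has a subrepresentation $K$ as in Theorem 2.1.

**Proof.** For $w\in W$, let $\partial w\in Z$ be the coboundary $h\mapsto hw-w$. The map $\partial$ is injective because $W^G=0$. By the cocycle identity, the formula
$$g\cdot u=u+\partial(u(g))$$
defines an action of $G$ on $Z$, for which $\partial$ is equivariant.

A cocycle is fixed by a group $G'$ exactly when it vanishes on $G'$. The space $I(G')$ is the annihilator of these fixed vectors. So $\dim I(G')$ is the rank of the map restricting cocycles in $Z$ to $G'$. This proves b). It also proves a), since $u\mapsto u(g)$ maps $Z$ onto $(g-1)W$.

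A non-zero subrepresentation of $Z$ contains some $\partial(u(g))\ne0$, and hence contains $\partial W$. Dually, every proper subrepresentation of $E$ lies in $K=(\partial W)^\perp$. Finally, the projection $E\to E/K=W^*$ maps $(g-1)E$ onto $(g-1)W^*$. By a) these spaces have the same dimension, so $K\cap(g-1)E=0$. ∎

**Proposition 2.3.** A simple perverse sheaf $Q$ on $\mathbf P^2$ satisfies
$$R(Q)\,(\delta_0+\delta_1)\le\delta_1^2.\tag{2.4}$$

**Proof.** If $Q$ is constant or is supported at a point, then $R(Q)=0$.

Suppose that $Q$ is the intersection complex of an irreducible local system on an open part of an irreducible curve. By (1.1), $R(Q)$ is the dimension of the space of invariants of this local system. So $R(Q)=0$ unless the local system is trivial. In the trivial case let the curve have degree $b$ and geometric genus $\gamma$. Then $R(Q)=1$, $\delta_1=b$ and $\delta_0=2\gamma-2+2b$. Inequality (2.4) becomes $2\gamma\le(b-1)(b-2)$, which is true.

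In the remaining case $Q$ is the intersection complex of a non-trivial irreducible local system on $\mathbf P^2-B$, with fibre $W$. Take $B$ minimal, so that all meridians act non-trivially, and let $E$ be as in Lemma 2.2.

Outside the finite set $\operatorname{Sing}B$, the complex $Q[-2]$ is the underived direct image of the local system. The costalks of $Q$ at points vanish in degrees $\le0$. So removing $\operatorname{Sing}B$ from an open set does not change the cohomology of $Q$ in degrees $\le-1$. The Leray sequence now gives
$$H^{-2}(\mathbf C^2,Q)=0,\qquad H^{-1}(\mathbf C^2,Q)=Z/\partial W .$$
Hence $R(Q)=\dim Z=\dim E$.

Apply the same argument to a ball about $p$. The stalk $Q_p$ has cohomology $W^{G_p}$ in degree $-2$, the quotient of $Z_p$ by the coboundaries in degree $-1$, and nothing else. Therefore
$$\chi(Q_p)=\dim W-\dim Z_p .$$

At a smooth point of $B$ lying on $B_i$ this number is $\dim W-r_i$. So (1.1) gives $\delta_1=\nu$. Next compute $\chi(\mathbf C^2,Q)$ by means of the vertical pencil. By (1.1), $\delta_0$ is the sum over the special vertical lines of the difference between their Euler characteristic and that of a general one, both with coefficients in $Q$. Hence
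$$\delta_0=\sum_p\bigl(\chi(Q_p)-\dim W+\nu_p\bigr)=\sum_p(\nu_p-\dim Z_p)\le\sum_p(\nu_p-\rho_p).$$
Now (2.4) follows from (2.1). ∎

## 3. A Lefschetz type theorem.

**Theorem 3.1.** Let $P$ be a simple perverse sheaf on $\mathbf P^N$. Then for every $k\ge0$,
$$(\delta_k+\delta_{k+1})\operatorname{rank}\partial_k\ \ge\ \delta_k\,\delta_{k+1}.$$

**Proof.** We may assume that $\delta_k$ and $\delta_{k+1}$ are positive. Then the support of $P$ has dimension greater than $k$. By Lemma 1.2 we may replace $P$ by $P|_{\Lambda_k}[-k]$ and assume $k=0$. Enlarging the ambient space, we may also assume $N\ge3$. Since $\operatorname{rank}\partial_0=\delta_1-R(P)$, the assertion is (2.4) for $P$. We shall find a simple sheaf on $\mathbf P^2$ with the same $\delta_0$, $\delta_1$ and $R$.

Let $\Lambda$ be a generic linear subspace of codimension $3$. Let $\sigma$ be the blow-up of $\Lambda$, let $\pi$ be the projection of the blown-up space to $\mathbf P^2$, and put
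$$\mathcal N=R\pi_*\sigma^*P .$$
Choose in $\mathbf P^2$ a generic line at infinity and a generic affine flag $a_0\supset a_1\supset a_2$. The corresponding subspaces through $\Lambda$ may serve as $H$, $\Lambda_1$ and $\Lambda_2$.

For $i=0,1,2$, the space $\pi^{-1}(a_i)$ is the disjoint union of $A_i$ and the divisor $\Lambda\times a_i$. By transversality, the cohomology of $\sigma^*P$ with supports in this divisor is $R\Gamma(\Lambda,P)[-2]$. The restriction maps between these complexes for different $i$ are isomorphisms. Consequently
$$H^*(a_i,a_j;\mathcal N)=H^*(A_i,A_j;P)\qquad(0\le i<j\le2).\tag{3.1}$$

We claim that the perverse cohomology sheaves of $\mathcal N$ have altogether exactly one non-constant simple constituent $Q$, and that it occurs in degree $0$.

The hyperplanes containing $\Lambda$ form a generic plane $\Pi$ in the dual space, and $\Pi$ is the dual of our $\mathbf P^2$. There is a natural morphism
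$$(\operatorname{Rad}_NP)|_\Pi[2-N]\longrightarrow\operatorname{Rad}_2\mathcal N .\tag{3.2}$$
Indeed, the source is computed on the family of hyperplanes parametrized by $\Pi$, and the target on the family of their blow-ups along $\Lambda$. The second family maps to the first. This map is an isomorphism outside $\Lambda\times\Pi$ and a $\mathbf P^1$-bundle over it. So the cone of (3.2) is the constant complex with fibre $R\Gamma(\Lambda,P)[-1]$.

Since $\delta_0>0$, the sheaf $P$ is not constant. By Theorem 1.3, $\operatorname{Rad}_NP$ has a single non-constant constituent $P'$, in degree $0$.

Suppose that the support of $P'$ had codimension at least $2$. Then all members of a generic pencil of hyperplanes would have the same Euler characteristic with coefficients in $P$. Computing the Euler characteristic of the total space of the pencil, we would get
$$\chi(\mathbf P^N,P)+\chi(\Lambda_2,P)=2\chi(\Lambda_1,P).$$
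By (1.1) this says $\delta_0=0$, a contradiction.

Hence the support of $P'$ has codimension at most $1$. By Lemma 1.2 and its proof, $P'|_\Pi[2-N]$ is simple and non-constant. The claim now follows from (3.2) and Theorem 1.3 for $\mathbf P^2$.

Constant complexes have no cohomology on the pairs $(a_i,a_j)$. So $\mathcal N$ may be replaced by $Q$ in (3.1). Thus $P$ and $Q$ have the same $\delta_0$, $\delta_1$ and $R$, and Proposition 2.3 completes the proof. ∎

**Corollary 3.2.** If $P$ is simple, $k\ge1$ and $\delta_k>0$, then
$$\dim H^{-k}(A_0,P)\ \le\ \frac{\delta_k\,(\delta_k^2-\delta_{k-1}\delta_{k+1})}{(\delta_{k-1}+\delta_k)(\delta_k+\delta_{k+1})}.\tag{3.3}$$
If $P$ is the intersection complex of an irreducible projective variety $X$ of dimension $m$, the left side equals
$$\dim IH^{m-k}(X)-\dim IH^{m-k-2}(X).$$

**Proof.** The left side is $\delta_k-\operatorname{rank}\partial_{k-1}-\operatorname{rank}\partial_k$, so (3.3) follows from Theorem 3.1. The last statement follows from the Gysin sequence of $X\cap H\subset X$ and the weak and hard Lefschetz theorems [BBD]. ∎

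For smooth $X$ this is (0.3).

**Example 3.3.** Let $X$ be a smooth surface of degree $d$, with irregularity $q$ and hyperplane class $h$. Then
$$\delta_0=c_2+2K_Xh+3d,\qquad\delta_1=K_Xh+3d,\qquad R=2q+d-1 .$$
Theorem 3.1 for $k=0$ reads
$$(2q+d-1)(c_2+3K_Xh+6d)\le(K_Xh+3d)^2 .$$
Equality holds for all smooth surfaces in $\mathbf P^3$. For the Segre product of two smooth plane curves of degree $a$, the two sides are $a^2(a^2+3)(4a^2-6a+3)$ and $4a^6$. Their ratio tends to $1$, and $2q\sim d$. So the coefficient of $q$ cannot be increased.

## 4. Bounds for the order of $\pi_n$.

In this section $V\subset\mathbf P^{n+1}$, $n\ge2$, has degree $d\ge2$ and isolated singularities, and $H$ is generic. Put $U=\mathbf P^{n+1}-(V\cup H)$. We use the following facts from [L, Lemma 1.5 and Corollary 4.8]:

- $\pi_1(U)=\mathbf Z$, and $\pi_i(U)=0$ for $1<i<n$;
- $t$ acts semisimply on $\pi_n(U)\otimes\mathbf Q$, and its eigenvalues are $d$-th roots of unity.

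Let $L_\lambda$ be the rank one local system on $U$ with monodromy $\lambda$. The Hurewicz theorem and the Wang sequence of the universal cover give
$$m_\lambda=m_{\bar\lambda}=\dim H^n(U,L_\lambda).$$

**Theorem 4.1.** Let $\lambda^d=1$. Then $e_\lambda\le d(d-1)^n$, and
$$m_\lambda\le\frac{(d-1)^{n-1}\,e_\lambda}{d^2(d-1)^{n-1}-e_\lambda}.$$

**Proof.** Since $\lambda^d=1$, the local system $L_\lambda$ extends to $\mathbf P^{n+1}-V$. Let $j$ be the inclusion of this set in $\mathbf P^{n+1}$. We define a perverse sheaf $\mathcal P$ with a simple subobject $P_\lambda$.

- For $\lambda\ne1$, let $\mathcal P=Rj_*L_\lambda[n+1]$ and $P_\lambda=j_{!*}L_\lambda[n+1]$.
- For $\lambda=1$, let $\mathcal P$ be the quotient of $Rj_*\mathbf C[n+1]$ by the constant sheaf. It is the Verdier dual of $\mathbf C_V[n]$. Let $P_1$ be the intersection complex of $V$, which is irreducible because $n\ge2$.

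In both cases $\mathcal P/P_\lambda$ is supported on $\operatorname{Sing}V$. Hence
$$H^{-1}(A_0,P_\lambda)=H^{-1}(A_0,\mathcal P)=H^n(U,L_\lambda).$$

The stalks of $P_\lambda$ vanish in degrees $\ge0$. So the stalk of $\mathcal P/P_\lambda$ at $p$ is $H^{n+1}(B_p-V,L_\lambda)$, where $B_p$ is a Milnor ball. By the Wang sequence of the Milnor fibration, its dimension is $\dim\ker(T_p-\lambda)$.

The Euler characteristics of $U$ and of its sections are well known (cf. [Di, Ch. 5]):
$$(-1)^{n+1}\chi(U)=(d-1)^{n+1}-\sum_p\mu_p,$$
$$\chi(U\cap A_k)=(1-d)^{n+1-k}\qquad(1\le k\le n+1).$$
The constant sheaf does not contribute to $\delta_0,\delta_1,\delta_2$. So (1.1) gives, for $P_\lambda$,
$$\delta_0=d(d-1)^n-e_\lambda,\qquad\delta_1=d(d-1)^{n-1},\qquad\delta_2=d(d-1)^{n-2}.$$

The first assertion is $\delta_0\ge0$. By Theorem 3.1,
$$m_\lambda\le\frac{\delta_1^2}{\delta_0+\delta_1}-\frac{\delta_1\delta_2}{\delta_1+\delta_2}=\frac{d^2(d-1)^{2n-2}}{d^2(d-1)^{n-1}-e_\lambda}-(d-1)^{n-1}.\tag{4.1}$$
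This is the second assertion. ∎

In the next theorem the Milnor numbers are not assumed to be bounded.

**Theorem 4.2.** Suppose that the singularities of $V$ are rational and that $d\ge2n+4$. Let $\lambda=\exp(\pm2\pi i\,l/d)$ with $0\le l\le d/2$. Then
$$m_\lambda<d^2(d-1)^{2n-2}\Big/\binom{d-1-l}{n+1}.$$
Consequently there is a constant $c_n$, depending only on $n$, such that $m_\lambda\le c_nd^{n-1}$ for all $d$, all $\lambda$ and all $V$ with isolated rational singularities.

**Proof.** By (4.1), $m_\lambda<\delta_1^2/(\delta_0+\delta_1)$. Since $\delta_0\ge\dim H^0(A_0,P_\lambda)$, it suffices to show that
$$\dim H^0(A_0,P_\lambda)\ge\binom{d-1-l}{n+1}.\tag{4.2}$$

Let $F$ be the equation of $V$. If $\lambda=1$, put $Y=V$. Otherwise let $Y\subset\mathbf P^{n+2}$ be the cyclic cover $w^d=F$. The cover contains $V$ as a Cartier divisor and is smooth outside it. So $Y$ has isolated rational singularities [E].

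Let $Y_0$ be the part of $Y$ over $A_0$. Then $H^0(A_0,P_\lambda)$ is the middle intersection cohomology of $Y_0$ if $\lambda=1$, and an eigenspace of the covering group in it otherwise. Conjugate eigenspaces have the same dimension.

Take a resolution $\tilde Y\to Y$ which is an isomorphism over the smooth locus. By the decomposition theorem [BBD], $H^*(\tilde Y_0)$ and $IH^*(Y_0)$ have the same image in the cohomology of $Y_0-\operatorname{Sing}Y$. Holomorphic forms of top degree on $\tilde Y$ inject into the cohomology of any non-empty Zariski open subset [De, 3.2.13]. As the singularities are rational, these forms are the sections of $\omega_Y$.

For $\lambda=1$ they form a space of dimension $\binom{d-1}{n+1}$. For $\lambda\ne1$, consider the forms
$$\operatorname{Res}\frac{w^{l-1}g\,\Omega}{w^d-F},\qquad\deg g=d-n-2-l,$$
where $\Omega$ is the standard homogeneous volume form of $\mathbf P^{n+2}$ and $g$ does not involve $w$. They span a space of dimension $\binom{d-1-l}{n+1}$, on which the generator of the covering group acts by $\lambda$ or $\bar\lambda$. This proves (4.2).

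For $d<2n+4$ use the trivial bound $m_\lambda\le\delta_1$. ∎

**Remark 4.3.** Suppose that the singular locus of $V$ has dimension $k\le n-2$. By [L, Lemma 1.5], both theorems apply to $\pi_{n-k}(U)$ after passing to a generic linear section of codimension $k$.

## 5. Hypersurfaces with maximal $\pi_n$.

Let $V$ have $\kappa$ nodes and no other singularities, and assume that $(n+1)d$ is even. The only possible root is $\lambda=(-1)^{n+1}$, and $e_\lambda=2\kappa$. By [Di, Theorem 6.4.5], the rank of $\pi_n(U)$ is
$$m_\lambda=h^1\bigl(\mathcal I_\Sigma(k_0)\bigr),\qquad k_0=\tfrac12(n+1)d-n-2,\tag{5.1}$$
where $\Sigma$ is the set of nodes.

**Proposition 5.1.** Let $l_i,l_i'$ be generic linear forms and, for even $d$, let $g$ be a generic form of degree $d/2$. Equality holds in Theorem 4.1 for

a) the surface $l_1\cdots l_d=g^2$, for which $\pi_2$ has rank $d-1$;

b) the threefold $l_1\cdots l_d=l_1'\cdots l_d'$, for which $\pi_3$ has rank $(d-1)^2$.

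**Proof.** By Bertini's theorem the singular points are given by $l_i=l_j=g=0$ in case a), and by $l_i=l_j=l'_a=l'_b=0$ in case b). They are nodes, and their numbers are $\frac d2\binom d2$ and $\binom d2^2$. In both cases $e_\lambda=\frac12d^2(d-1)^{n-1}$. So the bound of Theorem 4.1 is $(d-1)^{n-1}$.

The structure sheaf of the union of the subspaces $l_i=l_j=0$ has the resolution
$$0\to\mathcal O(-d)^{d-1}\to\mathcal O(1-d)^d\to\mathcal O .$$
Tensor it with the Koszul complex of $g$ in case a), and with the analogous resolution for the $l'_i$ in case b). We obtain a resolution of $\mathcal O_\Sigma$ of length $n+1$.

After twisting by $k_0$, the last term is a sum of $(d-1)^{n-1}$ copies of $\mathcal O(-n-2)$. All other summands have larger degree. Hence $h^1(\mathcal I_\Sigma(k_0))=(d-1)^{n-1}$. ∎

In particular the exponent $n-1$ in Theorem 4.2 cannot be lowered for $n=2$ or $n=3$.

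**Examples 5.2.** The Jacobian ideal vanishes on $\Sigma$. So (5.1) gives $m_\lambda\ge\kappa-\gamma$, where $\gamma$ is the dimension of the Jacobian ring in degree $k_0$. For the following classical hypersurfaces this lower bound equals the upper bound (0.1).

| $V$ | $n$ | $d$ | $\kappa$ | $\gamma$ | $\kappa-\gamma$ | bound (0.1) |
|---|---|---|---|---|---|---|
| Kummer quartic | 2 | 4 | 16 | 10 | 6 | 6 |
| Barth sextic | 2 | 6 | 65 | 52 | 13 | 13 |
| Segre cubic | 3 | 3 | 10 | 5 | 5 | 5 |
| Burkhardt quartic | 3 | 4 | 45 | 30 | 15 | 15 |

For any nodal sextic surface the two bounds give $\kappa-52\le5\kappa/(90-\kappa)$, that is,
$$(\kappa-65)(\kappa-72)\ge0 .$$
Together with Miyaoka's bound $\kappa\le66$ [Mi], this recovers the theorem of Jaffe and Ruberman [JR] that $\kappa\le65$, without the use of codes.
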